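\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\gG}{\Gamma}
\newcommand{\gep}{\varepsilon}

\title[Zero-temperature Ising dynamics on orderable groups]{Fixation of the zero-temperature stochastic Ising model on orderable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider zero-temperature Glauber dynamics on a Cayley graph, with finite-range ferromagnetic couplings and independent initial spins. Fontes, Schonmann and Sidoravicius showed that, for the nearest-neighbor model on $\Z^d$, $d\ge2$, every spin ends up ``plus'' if the initial density of ``plus'' is close to one. We prove this, with a stretched exponential tail, for all couplings on all non-cyclic bi-orderable groups. We also show that a non-cyclic amenable group is left-orderable if and only if it has arbitrarily large generating sets on which all couplings behave in this way. The proof replaces the multi-scale analysis used on $\Z^d$ by a coagulation inequality for droplets, and uses the order to erode a droplet one line at a time.
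\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Glauber dynamics of the Ising model at zero temperature on the Cayley graph of a finitely generated group. Each spin, at the rings of its own Poisson clock, aligns with the weighted majority of its neighbors, and a coin decides ties. At time zero the spins are independent, and each is plus with probability $p$.

The question is whether the plus phase is stable: if $p$ is close enough to one, does every spin eventually stay plus? If so, we write $p_c<1$. Fontes, Schonmann and Sidoravicius \cite{FSS} proved this for the nearest-neighbor model on $\Z^d$, $d\ge2$. It fails on $\Z$ \cite{Arr}, and it fails on the honeycomb lattice, where a hexagon of minus spins is frozen. It has remained open which graphs have $p_c<1$. Beyond $\Z^d$, the positive results known to us are for trees and graphs built from trees \cite{CM,EN}, which are non-amenable.

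Here we prove that $p_c<1$ for every finite-range ferromagnet on every non-cyclic bi-orderable group. This includes all such models on $\Z^d$, $d\ge2$, the torsion-free nilpotent groups other than $\Z$, and amenable groups of exponential growth such as $\Z\wr\Z$. We show moreover that an order cannot be dispensed with: stability of the plus phase characterizes left-orderability among non-cyclic amenable groups.

The proof in \cite{FSS} is a multi-scale argument. It uses nested boxes, bootstrap percolation estimates inside them, and the fact that only polynomially many sites can influence the origin in a given time. A general amenable group offers neither such boxes nor polynomial growth. We follow the actual droplets instead. Their energy does not increase, so two droplets meet at a rate bounded by the product of their energies. This leads to a Smoluchowski-type inequality, which can be solved once the lifetime of a droplet is polynomial in its energy. The order on the group is used only to bound that lifetime.

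\medskip

We say nothing about the value of $p_c$. On $\Z^d$, $d\ge 2$, it is conjectured to be $1/2$, and Morris \cite{Mor} proved that it tends to $1/2$ as $d\to\infty$. For the analogous stability problem at positive temperature on $\Z^2$, see \cite{GS}.

\section{Model and results}

\subsection{Definition of the model}

Let $\gG$ be a finitely generated group with identity $o$. A \emph{ferromagnet} on $\gG$ is a function $J:\gG\to[0,\infty)$ with $J(o)=0$ and $J(s)=J(s^{-1})$, whose support $S$ is finite and generates $\gG$. The neighbors of $x$ are the sites $xs$, $s\in S$, and $d$ is the resulting graph distance. We identify a spin configuration with its set $A\subset\gG$ of minus spins, and put
\begin{equation}
|J|:=\sum_{s\in S}J(s),\qquad J_x(A):=\sum_{s\in S:\ xs\in A}J(s).
\end{equation}
Every site has an independent Poisson clock of rate one, and every ring comes with an independent fair coin. When the clock at $x$ rings and the configuration is $A$, the spin at $x$ becomes
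\begin{itemize}
\item minus if $J_x(A)>|J|/2$,
\item plus if $J_x(A)<|J|/2$,
\item the value of the coin if $J_x(A)=|J|/2$.
\end{itemize}

\begin{rem}
We use the same clocks and coins for all initial conditions, and write $\Phi_t(A)$ for the configuration at time $t$ started from $A$. In this standard graphical construction, the spin at $o$ at time $t$ depends on $A$ only through a random set of sites that is almost surely finite.
\end{rem}

Under $\bP_p$, the set $A_0$ contains each site independently with probability $1-p$, and $A_t:=\Phi_t(A_0)$. Define
\begin{equation}
\cT:=\sup\{t\ge0 : o\in A_t\},\qquad p_c(J):=\inf\{p:\bP_p[\cT<\infty]=1\},
\end{equation}
with $\sup\emptyset=0$. If $\cT<\infty$ almost surely, then by invariance every spin fixates at plus.

There is one evident obstruction. A \emph{trap} is a finite non-empty set $A$ with $J_x(A)>|J|/2$ for all $x\in A$. A trap that starts minus stays minus, so $p_c(J)=1$ whenever a trap exists. The absence of traps is the \emph{shrink property} of De Santis and Lelli \cite{DL}, who relate it to the behavior of planar graphs at $p=1/2$; see also \cite{DS}. The closest earlier work on high densities with general interactions is that of Blanquicett \cite{Bla}. He extends the method of \cite{FSS} to a class of update rules on $\Z^2$ under a polynomial erosion hypothesis, which he verifies for a class of voter-type rules.

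\subsection{Results}

A group is \emph{left-orderable} if it has a total order invariant under left multiplication. It is \emph{bi-orderable} if it has one invariant under multiplication on both sides. Examples of bi-orderable groups are the torsion-free nilpotent groups, the free solvable groups, $\Z\wr\Z$, the Baumslag--Solitar groups $BS(1,n)$ with $n\ge2$, and Thompson's group $F$; see \cite{DNR}. Throughout, generating sets are finite, symmetric, and do not contain $o$.

\begin{theorem}\label{th:bi}
Let $\gG$ be a finitely generated bi-orderable group that is not cyclic. For every ferromagnet $J$ on $\gG$ there are $p_0<1$ and $C<\infty$ such that
\begin{equation}\label{eq:tail}
\bP_p[\cT>t]\le C\exp(-t^{1/15})\qquad\text{for all }p\ge p_0,\ t\ge0 .
\end{equation}
In particular $p_c(J)<1$.
\end{theorem}

The exponent is the same for all $\gG$ and $J$. We have not tried to optimize it.

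\begin{theorem}\label{th:am}
Let $\gG$ be a finitely generated amenable group that is not cyclic.
\begin{enumerate}
\item[(i)] If $\gG$ is left-orderable, then for every generating set $S$ there is $g\ne o$ such that the conclusion of Theorem \ref{th:bi} holds for every ferromagnet with support $S\cup\{g,g^{-1}\}$.
\item[(ii)] If $\gG$ is not left-orderable, then there is a finite set $S_*\subset\gG\setminus\{o\}$ such that every generating set containing $S_*$ is the support of a ferromagnet with $p_c=1$.
\end{enumerate}
\end{theorem}

So such a group is left-orderable exactly when each finite subset of $\gG\setminus\{o\}$ lies in a generating set on which all ferromagnets have $p_c<1$. For a non-cyclic nilpotent group, the two theorems show that all ferromagnets have $p_c<1$ if and only if the group is torsion-free.

The non-amenable case is much simpler, and we include it to complete the picture.

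\begin{theorem}\label{th:na}
A ferromagnet on a non-amenable group has $p_c<1$ if and only if it has no trap. In particular, $p_c<1$ for every ferromagnet on a non-amenable left-orderable group.
\end{theorem}

\begin{rem}[what is not proved]
For amenable groups that are left-orderable but not bi-orderable, we do not know whether the extra generator $g$ can always be omitted. Nor do we know whether, for a single ferromagnet on a non-cyclic amenable group, the absence of traps implies $p_c<1$.
\end{rem}

\section{Preparatory work}

Below, $c$ and $C$ are positive constants that may depend on $\gG$ and $J$ and may change from line to line.

\subsection{Monotonicity and energy}

The update rule is monotone, so $A\subset A'$ implies $\Phi_t(A)\subset\Phi_t(A')$. The \emph{energy} of a finite set is $\cE(A):=\sum_{x\in A}J_x(\gG\setminus A)$. For $x\notin A$,
\begin{equation}\label{eq:energy}
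\cE(A\cup\{x\})-\cE(A)=|J|-2J_x(A).
\end{equation}
Hence no update increases the energy. Only the endpoints of edges leaving $A$ can flip, so for finite $A$ the process $\Phi_t(A)$ has bounded jump rate. We write $\tau(A)$ for the time at which it becomes empty.

We use the thick boundary $\partial A:=\{x\notin A: d(x,A)\le2\}$, which satisfies $|\partial A|\le C\cE(A)$. Thus, for every finite $F$ and every $t$,
\begin{equation}\label{eq:bdry}
\cE(\Phi_t(F))\le|J|\,|F|\qquad\text{and}\qquad|\partial\Phi_t(F)|\le C|F| .
\end{equation}

If $\gG$ is not virtually cyclic, its balls of radius $r$ have at least $r^2/2$ elements \cite{WD}. The inequality of Coulhon and Saloff-Coste \cite{CSC} gives $|A|\le Cr\,\cE(A)$ whenever the ball of radius $r$ has at least $2|A|$ elements. For such groups we therefore have
\begin{equation}\label{eq:iso}
|A|\le C\cE(A)^2\qquad\text{for all finite }A .
\end{equation}

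Call $D$ \emph{closed} if $J_x(D)<|J|/2$ for all $x\notin D$. A dynamics started inside a closed set stays inside it. Intersections of closed sets are closed, so each $A$ has a smallest closed superset $[A]$. For finite $A$, one builds $[A]$ by repeatedly adding a site $x$ that has at least half of its weight in the current set. By \eqref{eq:energy} these additions do not increase the energy. Under \eqref{eq:iso} the procedure therefore stops, and
\begin{equation}\label{eq:closure}
|[A]|\le C\cE(A)^2 .
\end{equation}

\subsection{Main line of the proof}

The probabilistic part of the argument is the following criterion. It holds on any finitely generated group and is proved in Section \ref{sec:coag}.

\begin{proposition}\label{pr:coag}
Suppose that there are constants $M$ and $\kappa\ge1$ such that
\begin{equation}\label{eq:hyp}
\bE[\tau(A)]+|A|\le M\cE(A)^\kappa\qquad\text{for all finite }A\subset\gG .
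\end{equation}
Let $\gamma:=1/(3\kappa+2)$. Then there are $p_0<1$ and $C<\infty$ such that $\bP_p[o\in A_t]\le C\exp(-t^\gamma)$ for all $p\ge p_0$ and $t\ge0$.
\end{proposition}

To check \eqref{eq:hyp}, we cut the group into ordered lines, in such a way that the influence of the lower lines on a site is offset by that of the higher ones. Playing a neighbor above against a neighbor below, so as to erode a droplet slice by slice, is the device used on $\Z^d$ in \cite[Theorem 1.3]{FSS} and in \cite{Lac}. A reduction to a single line in the plane appears in \cite{Bla}. Before constructing the lines, we treat the case in which no estimate of $\tau$ is needed.

\subsection{A static strategy}

On a non-amenable group it is enough to look at the closure of the initial set. The argument adapts the one of Balogh, Peres and Pete \cite{BPP} for bootstrap percolation.

\begin{proof}[Proof of Theorem \ref{th:na}]
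Assume that there is no trap. By non-amenability there is $\iota>0$ with $\cE(B)\ge\iota|B|$ for all finite $B$. So finite sets have finite closures, and $[A_0]$ is the union of the sets $[A']$ over finite $A'\subset A_0$.

Suppose that $o$ lies in an infinite connected component of $[A_0]$. Then for each $n$ there is a finite $A'\subset A_0$ such that the component $B$ of $o$ in $[A']$ has at least $n$ sites. When a site of $B$ is added in the construction of $[A']$, all its neighbors already present lie in $B$. So $B$ arises from $B\cap A'$ by additions that do not increase the energy, and
\[
\iota|B|\le\cE(B)\le|J|\,|B\cap A_0| .
\]
At most $|S|^{2m}$ connected sets of size $m$ contain $o$. The probability that such a $B$ exists is thus at most $\sum_{m\ge n}\big(2|S|^2(1-p)^{\iota/|J|}\big)^m$, which tends to zero with $n$ if $p$ is close to one.

For such $p$, all components of $[A_0]$ are finite almost surely, and each evolves as a finite Markov chain. No non-empty state is a trap, so in each of them some minus spin flips at rate at least $1/2$. The chain is therefore absorbed in the empty set.

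Finally, let $x$ be the largest element of a finite set $A$ in a left-ordered group. For each $s\in S$, one of $xs$ and $xs^{-1}$ is larger than $x$. So $J_x(A)\le|J|/2$, and $A$ is not a trap.
\end{proof}

This strategy fails already on $\Z^d$ with nearest-neighbor couplings, where $[A_0]$ is the whole lattice for every $p<1$ \cite{Sch}. One has to use the fact that droplets die before they fill their closure.

\subsection{The geometrical construction}

\begin{definition}
A generating set $S$ of a group $H$ is \emph{sliceable} if there are an infinite cyclic subgroup $Z\le H$, generated by $S\cap Z$, and a total order on the left cosets of $Z$, with the following property. For all $x\in H$ and $s\in S\setminus Z$, the coset $xZ$ lies strictly between $xsZ$ and $xs^{-1}Z$. We call the cosets \emph{lines}.
\end{definition}

The order on the lines need not be invariant. We call a subset of a group sliceable if it is sliceable in the subgroup it generates. The next statement is proved in Section \ref{sec:erosion}.

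\begin{proposition}\label{pr:erosion}
If the support of $J$ is sliceable, then $\bE[\tau(D)]\le C|D|^2$ for every finite closed set $D$.
\end{proposition}

We find sliceable sets by descending through subgroups $K\le H$ for which $H/K$ has a total order invariant under left multiplication. Such subgroups are called \emph{left relatively convex}; see \cite{ADS}.

\begin{lemma}\label{lem:lift}
Let $S$ generate $H$, and let $K\le H$ be left relatively convex. If $S\cap K$ is non-empty and sliceable, then $S$ is sliceable.
\end{lemma}

\begin{proof}
Let $H_1:=\langle S\cap K\rangle$, and take $Z\le H_1$ and the order on $H_1/Z$ given by the hypothesis. Fix any total order on $H/H_1$, and a representative of each coset of $H_1$. Compare two lines of $H$ first by the cosets of $K$ that contain them. If these agree, compare the cosets of $H_1$ that contain them. If these agree too, write the lines as $gyZ$ and $gy'Z$, with $g$ the chosen representative and $y,y'\in H_1$, and compare $yZ$ with $y'Z$.

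For $s\in(S\cap K)\setminus Z$, the sites $x$, $xs$, $xs^{-1}$ lie in one coset of $H_1$, and the required property is inherited from $H_1$. For $s\in S\setminus K$, suppose that $sK>K$, the other case being symmetric. Invariance gives $K>s^{-1}K$, and then $xsK>xK>xs^{-1}K$.
\end{proof}

A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$.

\begin{lemma}\label{lem:slice}
Let $S$ be a non-empty generating set of $H$.
\begin{enumerate}
\item[(i)] If $H$ is bi-orderable, then $S$ is sliceable.
\item[(ii)] If $H$ is locally indicable, then $S\cup\{g,g^{-1}\}$ is sliceable for some $g\in H\setminus\{o\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both properties pass to subgroups and exclude torsion. We argue by induction on $|S|$. If $H$ is cyclic, take $Z=H$ and $g\in S$. Assume from now on that $H$ is not cyclic.

(i) It suffices to find a proper left relatively convex subgroup $K$ that meets $S$. Indeed, $S\cap K$ is then smaller than $S$, so the induction hypothesis and Lemma \ref{lem:lift} apply.

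If $H$ is abelian, then $H\cong\Z^n$ with $n\ge2$. Let $K$ be the kernel of a non-zero homomorphism to $\Z$ that vanishes at some $s\in S$.

Otherwise some $s\in S$ is not central. Let $K$ be its centralizer, which is left relatively convex by the following classical argument. The map $xK\mapsto xsx^{-1}$ identifies $H/K$ with the conjugacy class of $s$, and turns left multiplication into conjugation. Conjugation preserves a bi-invariant order, so restricting that order to the conjugacy class gives an invariant order on $H/K$.

(ii) Let $K$ be the kernel of a homomorphism from $H$ onto $\Z$. It is proper, non-trivial and left relatively convex. If $S\cap K\ne\emptyset$, the induction hypothesis applied to $S\cap K$ provides $g\in K$. If $S\cap K=\emptyset$, take any $g\in K\setminus\{o\}$. In both cases $(S\cup\{g,g^{-1}\})\cap K$ is sliceable, and Lemma \ref{lem:lift} concludes the proof.
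\end{proof}

\begin{proof}[Proof of Theorems \ref{th:bi} and \ref{th:am}(i) from Propositions \ref{pr:coag} and \ref{pr:erosion}]
By a theorem of Witte Morris \cite[Theorem B]{WM}, amenable left-orderable groups are locally indicable. So in both theorems Lemma \ref{lem:slice} shows that the support of $J$ is sliceable, for a suitable $g$ in the second one.

The group $\gG$ is torsion-free and not cyclic, hence not virtually cyclic, and \eqref{eq:closure} holds. By monotonicity and Proposition \ref{pr:erosion},
\[
\bE[\tau(A)]\le C|[A]|^2\le C\cE(A)^4 .
\]
Thus \eqref{eq:hyp} holds with $\kappa=4$, and $\bP_p[o\in A_t]\le C\exp(-t^{1/14})$ for $p\ge p_0$.

Suppose that $o$ is minus at some time in $[n,n+1]$. From the first such time, with conditional probability at least $e^{-1}$, its clock does not ring until time $n+1$. Therefore $\bP_p[\cT>t]\le e\sum_{n\ge\lfloor t\rfloor}\bP_p[o\in A_{n+1}]$, which gives \eqref{eq:tail}.
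\end{proof}

\subsection{The special role of cyclic subgroups}

The group $\Z$ is the base case of our construction, and yet it is excluded from the theorems. Proposition \ref{pr:erosion} holds on $\Z$, but \eqref{eq:iso} does not: intervals of any length have bounded energy, so the energy does not control the lifetime.

The extra generator in Theorem \ref{th:am} is needed when the descent runs out of generators before reaching a cyclic subgroup. For example, the Klein bottle group $\langle a,b\mid a^2=b^2\rangle$ is left-orderable, but $\{a^{\pm1},b^{\pm1}\}$ is not sliceable. With $Z=\langle a\rangle$ one has $bZ=b^{-1}Z$, and the choice $Z=\langle b\rangle$ is symmetric.

\section{Proof of Proposition \ref{pr:erosion}}\label{sec:erosion}

We use induction on $|D|$. Let $D\ne\emptyset$, and let $L$ be the highest line that meets $D$. Using a generator of $Z$, identify $L$ with $\Z$. The elements of $S\cap Z$ then act on $L$ as the steps $\pm a_1,\dots,\pm a_m$, where the $a_i$ are positive integers with greatest common divisor one. Put $r:=\max_i a_i$, and fix an integer $f\ge1$ such that every integer $n\ge f$ is a sum of $a_i$'s.

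Let $J^Z$ be the restriction of $J$ to $Z$. For $y\in L$ and $s\in S\setminus Z$, one of the two distinct sites $ys$ and $ys^{-1}$ lies on a line higher than $L$, and hence outside $D$. Consequently
\begin{equation}\label{eq:cancel}
J_y(A)-\tfrac12|J|\le J^Z_y(A)-\tfrac12|J^Z|\qquad\text{for all }A\subset D,\ y\in L .
\end{equation}

Let $b:=\max(D\cap L)$. Let $a$ be the largest point of $D\cap L$ such that $D$ has no point in $[a-r,a)$, and put $I:=D\cap[a,b]$. Consecutive points of $I$ differ by at most $r$, so $b-a+1\le r|I|$.

The set $D':=D\setminus I$ is closed. For sites outside $D$ this follows from the closedness of $D$. For $y\in I$ we have $J^Z_y(D')=0$, so \eqref{eq:cancel} gives $J_y(D')<|J|/2$. It remains to estimate the time needed to clear $I$.

\medskip

Let $(\xi_t)$ be the dynamics on $L$ with couplings $J^Z$, driven by the same clocks and coins, started from $(-\infty,b]$, and with the updates at sites larger than $b$ suppressed. Recall that $\Phi_t(D)\subset D$. By \eqref{eq:cancel}, every update preserves the inclusion
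\begin{equation}\label{eq:dom}
\Phi_t(D)\cap L\subset\xi_t .
\end{equation}

Call a non-empty $\xi\subset(-\infty,b]$ a \emph{down-set} if $y\in\xi$ implies $y-a_i\in\xi$ for all $i$. Let $\xi$ be a down-set and $y\le b$.
\begin{itemize}
\item If $y\in\xi$, then $J^Z_y(\xi)\ge|J^Z|/2$. Equality holds exactly when no $y+a_i$ is in $\xi$, that is, when $\xi\setminus\{y\}$ is a down-set.
\item If $y\notin\xi$, then no $y+a_i$ is in $\xi$, so $J^Z_y(\xi)\le|J^Z|/2$. Equality holds exactly when $\xi\cup\{y\}$ is a down-set.
\end{itemize}
Hence $(\xi_t)$ is the random walk on down-sets that jumps at rate $1/2$ between any two of them that differ at one site.

Let $\zeta$ be the hitting time of $W:=\{\xi:\max\xi<a\}$. A down-set with maximum $y$ contains $(-\infty,y-f]$, so at most $2^fr|I|$ states lie outside $W$. From any such state $\xi$, we reach $W$ by removing the maximum at most $r|I|$ times. Giving conductance $1/2$ to each edge, the effective resistance between $\xi$ and $W$ is thus at most $2r|I|$.

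For a walk with symmetric rates started at $\xi$, this resistance equals the expected time spent at $\xi$ before $\zeta$ \cite[Chapter 2]{LP}. From any other starting point the expected time is no larger. Summing over $\xi\notin W$, we get
\[
\bE[\zeta]\le C_0|I|^2,\qquad C_0:=2^{f+1}r^2 .
\]
By \eqref{eq:dom}, $\Phi_\zeta(D)\subset D'$. The strong Markov property, monotonicity and the induction hypothesis now give
\[
\bE[\tau(D)]\le\bE[\zeta]+\bE[\tau(D')]\le C_0|I|^2+C_0(|D|-|I|)^2\le C_0|D|^2 .
\]
This ends the proof.\qed

\section{Proof of Proposition \ref{pr:coag}}\label{sec:coag}

Put $q:=1-p$. In this section the constants may also depend on $M$ and $\kappa$, but not on $q$. Note that \eqref{eq:hyp} forces $\gG$ to be infinite.

By Markov's inequality, a set of energy at most $|J|k$ survives for a time $2M(|J|k)^\kappa$ with probability at most $1/2$. Since the energy does not increase, this bound can be iterated. For a suitable $c$,
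\begin{equation}\label{eq:life}
\bP[\tau(A)>t]\le\ell_k(t):=2\exp(-ct/k^\kappa)\qquad\text{whenever }\cE(A)\le|J|k .
\end{equation}

\subsection{Families and their droplets}

To a finite non-empty set $F$ we attach partitions $\cP_t(F)$, $t\ge0$, which become coarser with time. Their blocks are called \emph{families}. Each family carries a \emph{droplet}, which is a finite and possibly empty set. Distinct droplets will always be at distance at least $3$.

At time zero, the families are the components of $F$ when sites at distance at most $2$ are regarded as adjacent, and each family is its own droplet. Each droplet then follows the dynamics. The set formed by a site and its neighbors meets at most one droplet. So an update changes at most one droplet, and it acts on the union of the droplets as it acts on them separately.

An update may add a site $x$ to a droplet and so bring it within distance $2$ of some others. We then merge all the families involved, and give the new family the union of their droplets. We say that the merger takes place \emph{at} $x$. Just before the update, $x$ is adjacent to the first droplet and at distance exactly $2$ from the others. So $x$ belongs to the boundary $\partial$ of every droplet involved.

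Induction on the successive jumps gives the following consistency property. If $F'$ is a union of blocks of $\cP_t(F)$, then for all $u\le t$ the partition $\cP_u(F')$ is the restriction of $\cP_u(F)$ to $F'$, and $\Phi_u(F')$ is the union of the corresponding droplets. In particular, the droplet of a family $G$ at time $t$ is $\Phi_t(G)$.

Let $\theta_F\in[0,\infty]$ be the first time at which $\cP_t(F)=\{F\}$. If $0<\theta_F<\infty$, let $X_F$ be the site of the merger at that time. We shall estimate
\begin{equation}
w_k(t):=q^k\sum_{F:\,|F|=k}\bP\big[\theta_F\le t,\ o\in\partial\Phi_t(F)\big].
\end{equation}

\begin{lemma}\label{lem:indep}
Let $F_1,\dots,F_n$ be disjoint finite non-empty sets with union $F$. Then
\begin{multline*}
\bP\big[\cP_t(F)=\{F_1,\dots,F_n\},\ o\in\partial\Phi_t(F_i)\text{ for all }i\big]\\
\le\prod_{i=1}^n\bP\big[\theta_{F_i}\le t,\ o\in\partial\Phi_t(F_i)\big].
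\end{multline*}
\end{lemma}

\begin{proof}
The partition $\cP_u(F_i)$, together with its droplets, is a Markov jump process. It is affected only by the clocks within distance $1$ of $\Phi_u(F_i)$. Run these $n$ processes with the common clocks, and stop at the first time when two of the sets $\Phi_u(F_i)$ are within distance $2$. At each instant before that time, they use disjoint sets of clocks. So the stopped process has the same jump rates, and hence the same law, as if the $n$ processes had independent clocks and coins.

By consistency, on the event on the left the stopping time exceeds $t$ and $\theta_{F_i}\le t$ for all $i$. We pass to independent clocks and then drop the condition on the stopping time.
\end{proof}

\subsection{The coagulation inequality}

We use the following form of the mass transport principle \cite[Chapter 8]{LP}. Let $h(F,x)\ge0$ be random variables with $\bE[h(gF,gx)]=\bE[h(F,x)]$ for all $g\in\gG$. Then
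\begin{equation}\label{eq:mtp}
\sum_{|F|=k}\bE[h(F,o)]=\frac1k\sum_{|F|=k,\ o\in F}\bE\Big[\sum_{x\in\gG}h(F,x)\Big].
\end{equation}
To see this, write $1=k^{-1}\sum_{y\in F}1$ on the left and translate by $y^{-1}$.

\begin{lemma}\label{lem:smol}
For all $k\ge1$ and $t\ge0$,
\begin{equation}\label{eq:smol}
w_k(t)\le(Cq)^k\ell_k(t)+Ck\int_0^t\ell_k(t-u)\,Q_k(u)\,du ,
\end{equation}
where
\[
Q_k(u):=\sum_{n\ge2}\ \sum_{\substack{k_1+\dots+k_n=k\\ k_i\ge1}}w_{k_1}(u)\cdots w_{k_n}(u).
\]
\end{lemma}

\begin{proof}
We split $w_k(t)$ according to whether $\theta_F=0$ or $\theta_F>0$.

If $\theta_F=0$, then $F$ is connected in a graph of bounded degree, and at most $C^k$ such sets of size $k$ contain $o$. By \eqref{eq:bdry} and \eqref{eq:life}, $\bE|\partial\Phi_t(F)|\le Ck\,\ell_k(t)$. So by \eqref{eq:mtp} these sets contribute at most $(Cq)^k\ell_k(t)$.

For the other sets, \eqref{eq:bdry}, \eqref{eq:life} and the strong Markov property at $\theta_F$ give
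\[
\bE\big[|\partial\Phi_t(F)|\,;\,0<\theta_F\le t\big]\le Ck\,\bE\big[\ell_k(t-\theta_F)\,;\,0<\theta_F\le t\big].
\]
We sum over the sets $F\ni o$ of size $k$ and apply \eqref{eq:mtp} to both sides. On the left we take for $h(F,x)$ the indicator of $\{0<\theta_F\le t,\ x\in\partial\Phi_t(F)\}$. On the right we take $\ell_k(t-\theta_F)$ times the indicator of $\{0<\theta_F\le t,\ X_F=x\}$. The contribution of these sets to $w_k(t)$ is thus at most
\begin{equation}\label{eq:root}
Ck\,q^k\sum_{|F|=k}\bE\big[\ell_k(t-\theta_F)\,;\,0<\theta_F\le t,\ X_F=o\big].
\end{equation}

Let $R_u(F)$ be the event that $\cP_u(F)$ has at least two blocks and that $o\in\partial\Phi_u(G)$ for every block $G$. If $\theta_F=u$ and $X_F=o$, then the clock at $o$ rings at time $u$, and this event holds just before the ring. The clock has rate one, so the expectation in \eqref{eq:root} is at most
\[
\int_0^t\ell_k(t-u)\,\bP[R_u(F)]\,du .
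\]
Finally, we sum over the possible blocks and use Lemma \ref{lem:indep}. This gives $q^k\sum_{|F|=k}\bP[R_u(F)]\le Q_k(u)$.
\end{proof}

\subsection{Solving the inequality}

The inequality \eqref{eq:smol} resembles Smoluchowski's equation with multiplicative kernel \cite{Ald}, with a killing term added. To absorb the factor $k$ we use an exponential weight that weakens with time, as in the abstract Cauchy--Kovalevskaya theorem \cite{Nis}. The killing is what allows the weight to stay positive forever. Set
\[
\lambda(t):=1+(1+t)^{-\gamma},\qquad\rho(t):=\exp(-t^\gamma).
\]

\begin{lemma}\label{lem:solve}
There is $q_0>0$ such that $w_k(t)\le e^{-k}\rho(t)$ for all $q\le q_0$, $k\ge1$ and $t\ge0$.
\end{lemma}

\begin{proof}
We first check that, for all $k\ge1$ and $0\le u\le t$,
\begin{equation}\label{eq:key}
\ell_k(t-u)\,e^{-k(\lambda(u)-\lambda(t))/2}\,\rho(u)^{3/2}\le C\rho(t).
\end{equation}
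This is clear if $t\le1$. If $u\ge t/2$, it follows from $\frac32 2^{-\gamma}\ge1$. If $t\ge1$ and $u\le t/2$, then $\lambda(u)-\lambda(t)\ge ct^{-\gamma}$, and the left side is at most
\[
2\exp\big(-ct/k^\kappa-ckt^{-\gamma}\big).
\]
When $k\ge t^{3\gamma}$ we have $kt^{-\gamma}\ge t^{2\gamma}$. When $k<t^{3\gamma}$ we have $t/k^\kappa\ge t^{1-3\gamma\kappa}=t^{2\gamma}$. In both cases the bound is at most $2\exp(-ct^{2\gamma})\le C\rho(t)$, and \eqref{eq:key} follows.

We also have $\rho(u)^{1/2}\le C|\lambda'(u)|$. Together with \eqref{eq:key}, this gives
\begin{multline}\label{eq:int}
k\int_0^t\ell_k(t-u)e^{-k\lambda(u)}\rho(u)^2\,du\\
\le Ce^{-k\lambda(t)}\rho(t)\int_0^tk|\lambda'(u)|\,e^{-k(\lambda(u)-\lambda(t))/2}\,du
\le2Ce^{-k\lambda(t)}\rho(t).
\end{multline}

We now prove by induction on $k$ that, for a suitable $\gep\le1/16$ and all small $q$,
\begin{equation}\label{eq:ind}
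w_k(t)\le\gep k^{-2}e^{-k\lambda(t)}\rho(t)\qquad\text{for all }t\ge0 .
\end{equation}
Since $\lambda\ge1$, this implies the lemma. Note that $Q_1=0$, and that $Q_k$ involves only indices smaller than $k$. From $\sum_{i+j=k}i^{-2}j^{-2}\le8k^{-2}$ and the induction hypothesis,
\[
Q_k(u)\le k^{-2}e^{-k\lambda(u)}\rho(u)^2\sum_{n\ge2}8^{n-1}\gep^n\le16\gep^2k^{-2}e^{-k\lambda(u)}\rho(u)^2 .
\]
By \eqref{eq:int}, the second term in \eqref{eq:smol} is at most $C_1\gep^2k^{-2}e^{-k\lambda(t)}\rho(t)$, where $C_1$ does not depend on $k$, $\gep$ or $q$. We fix $\gep:=\min(1/16,\,1/(2C_1))$.

For the first term, \eqref{eq:key} with $u=0$ gives $\ell_k(t)\le Ce^{k/2}\rho(t)$. So if $q$ is small enough, then for all $k$ and $t$,
\[
(Cq)^k\ell_k(t)\le\tfrac12\gep k^{-2}e^{-2k}\rho(t).
\]
As $\lambda\le2$, adding the two bounds proves \eqref{eq:ind}.
\end{proof}

We can now finish the proof of Proposition \ref{pr:coag}. Let $\Lambda\subset\gG$ be finite. If $o\in\Phi_t(A_0\cap\Lambda)$, then $o$ lies in the droplet of some family $F\subset A_0$, and by consistency $\theta_F\le t$. The initial set is independent of the clocks and coins, so
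\[
\bP_p\big[o\in\Phi_t(A_0\cap\Lambda)\big]\le\sum_{k\ge1}q^k\sum_{|F|=k}\bP\big[\theta_F\le t,\ o\in\Phi_t(F)\big].
\]
A finite non-empty set has non-empty boundary. Hence \eqref{eq:hyp} and \eqref{eq:bdry} give $|\Phi_t(F)|\le Ck^\kappa|\partial\Phi_t(F)|$ when $|F|=k$. Applying \eqref{eq:mtp} to the droplet and to its boundary, we see that the $k$-th term above is at most $Ck^\kappa w_k(t)$. By Lemma \ref{lem:solve}, the sum is at most $C\rho(t)$, uniformly in $\Lambda$. It remains to let $\Lambda$ increase to $\gG$.\qed

\section{From fixation to orderability}

We prove Theorem \ref{th:am}(ii). A point $x$ of a set $Y\subset\gG$ is \emph{extreme} if there is no $h\ne o$ with both $xh\in Y$ and $xh^{-1}\in Y$. This notion is due to Bowditch \cite{Bow}. Linnell and Witte Morris \cite[Theorem 6.4]{LWM} proved that an amenable group in which every finite non-empty set has an extreme point is locally indicable. Locally indicable groups are left-orderable \cite{BH}.

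So if $\gG$ is amenable and not left-orderable, it contains a finite non-empty set $Y$ with no extreme point. The same then holds for every left translate of $Y$, and we may assume that $o\in Y$. Put $S_*:=Y^{-1}Y\setminus\{o\}$.

Let $S\supset S_*$ be a generating set. Partition it into sets $S_1,\dots,S_n$ of the form $\{s,s^{-1}\}$, and let $J:=3^i$ on $S_i$. We claim that $J$ has a trap, so that $p_c(J)=1$.

Suppose that it has none. By amenability there is a finite set $F$ with
\begin{equation}\label{eq:folner}
|F|>(1+|Y|)\,\cE(F).
\end{equation}
Since no subset of $F$ is a trap, we can enumerate $F$ so that $J_x(F_x)\le|J|/2$ for every $x\in F$, where $F_x$ is the set of sites listed after $x$. Define
\[
e_i(x):=|S_i|-2\,\#\{s\in S_i:xs\in F_x\},\qquad e(x):=\sum_{i=1}^n3^ie_i(x).
\]
Then $e(x)=|J|-2J_x(F_x)$ is a non-negative integer, and \eqref{eq:energy} gives $\sum_{x\in F}e(x)=\cE(F)$. Hence $e(x)=0$ for all but at most $\cE(F)$ sites of $F$. The $e_i(x)$ are integers in $[-2,2]$, and $3^i>2\sum_{1\le j<i}3^j$. So $e(x)=0$ forces $e_i(x)=0$ for every $i$.

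Since $Y\subset S\cup\{o\}$ and $J\ge1$ on $S$, at most $\cE(F)$ elements $g\in F$ satisfy $gY\not\subset F$. For at most $|Y|\,\cE(F)$ further elements, $gY$ contains a site where $e>0$. By \eqref{eq:folner}, some translate $gY$ lies in $F$ and has $e=0$ at all its sites.

Let $x$ be the first site of $gY$ in the enumeration. It is not extreme in $gY$, so there is $h\in S_*$ with $xh$ and $xh^{-1}$ both in $F_x$. For the index $i$ with $h\in S_i$, this gives $e_i(x)=-|S_i|\ne0$, a contradiction.\qed

\end{document}
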